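# Near-Exponential Hardness of Approximating Euclidean $k$-Median within $1.152$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Euclidean $k$-median problem, $k$ centers are placed anywhere in $\mathbb R^d$ so as to minimize the total distance from $n$ given points to their nearest centers. Bhattacharya, Goyal and Jaiswal ruled out a polynomial-time $(1+\varepsilon)$-approximation, for an unspecified $\varepsilon>0$, under the Unique Games Conjecture. Cohen-Addad, Karthik and Lee obtained the factor $1.015$, and $1.08$ under a version of their Johnson Coverage Hypothesis.

We show that a larger factor is out of reach even in almost exponential time. Under the randomized Exponential Time Hypothesis, every factor below $1+(\sqrt2-1)/e>1.152$ requires time $2^{n^{1-o(1)}}$. The exponent is optimal up to the $o(1)$.

If the algorithm may open $\beta k$ centers, for any constant $\beta\ge1$, the same time bound holds below the factor $1+(\sqrt2-1)e^{-\beta}$. We match this as $\beta\to\infty$ by a polynomial-time algorithm with factor $1+(\sqrt2-1+o(1))e^{-\beta}$. All results hold for $k$-means with $1$ in place of $\sqrt2-1$.

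## 1 Introduction

We treat the two standard objectives together.

**Definition 1.1 ($k$-median and $k$-means).** For $\mathcal X\subset\mathbb R^d$ of size $n$ and $p\in\{1,2\}$, let
$$\Phi_p(C,\mathcal X)=\sum_{x\in\mathcal X}\min_{c\in C}\|x-c\|^p .$$
The task is to minimize $\Phi_p$ over sets $C\subset\mathbb R^d$ of at most $k$ centers. The minimum is denoted by $OPT_p(\mathcal X,k)$. The case $p=1$ is $k$-median and the case $p=2$ is $k$-means.

This is the continuous version, in which there is no list of candidate centers. Bhattacharya, Goyal and Jaiswal [BGJ20] proved that it has no polynomial-time approximation scheme for $p=1$, assuming the Unique Games Conjecture. Their theorem leaves open how large the hard factor is and how much time it takes to achieve it. We improve both at once.

The randomized Exponential Time Hypothesis (rETH) states that, for some $c>0$, no bounded-error algorithm decides 3SAT on $N_0$ variables in time $2^{cN_0}$. By the sparsification lemma [IPZ01], $N_0$ may instead count clauses. Write
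$$\lambda(n)=2^{\sqrt{\log n\,\log\log n}}=n^{o(1)} .$$

**Theorem 1 (Main Theorem).** *Assume rETH. For every $\alpha<1+(\sqrt2-1)/e$ there is a constant $C$ such that no randomized algorithm approximates Euclidean $k$-median within $\alpha$ in time $2^{n/\lambda(n)^C}$, even in dimension $O(\log n)$.*

Dynamic programming over subsets gives a $(1+\varepsilon)$-approximation in time $2^{O(n)}$. So settling for the factor $1.152$ saves at most a factor $n^{o(1)}$ in the exponent. Our reduction runs in randomized polynomial time, so it also excludes polynomial-time algorithms unless $\mathsf{NP}\subseteq\mathsf{BPP}$.

**Corollary 1.1.** *Assume rETH and fix $\delta\in(0,1)$. There is no $1.152$-approximation running in time $2^{k^{1-\delta}}\mathrm{poly}(n,d)$. If points may be repeated, there is no polynomial-time one even for $k\le(\log n)^{1+\delta}$ and $d=O(\log\log n)$.*

We next relax the number of centers.

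**Definition 1.2.** An *$(\alpha,\beta)$-approximation algorithm* returns at most $\beta k$ centers whose cost is at most $\alpha\cdot OPT_p(\mathcal X,k)$.

In [BGJ20], some $\alpha>1$ is shown to be hard when $\beta<1.015$ for $k$-median, and when $\beta<1.28$ for $k$-means. That paper asks whether hardness persists for $\beta\ge2$, and whether one constant $\beta$ can serve every $\alpha>1$. The answers are yes and no, respectively. Put $c_p=2^{p/2}-1$, so that $c_1=\sqrt2-1$ and $c_2=1$.

**Theorem 2 (Bi-criteria hardness).** *Assume rETH. For $p\in\{1,2\}$, $\beta\ge1$ and $\alpha<1+c_pe^{-\beta}$, there is a constant $C$ such that no randomized $(\alpha,\beta)$-approximation algorithm runs in time $2^{n/\lambda(n)^C}$, even in dimension $O(\log n)$.*

**Theorem 3 (Bi-criteria algorithm).** *For $p\in\{1,2\}$, $\varepsilon>0$ and every sufficiently large constant $\beta$, there is a randomized polynomial-time $(1+(c_p+\varepsilon)e^{-\beta},\beta)$-approximation algorithm.*

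Thus, for large $\beta$, the complexity passes from polynomial to nearly exponential at the factor $1+(c_p+o(1))e^{-\beta}$.

### 1.1 Related Work

Awasthi, Charikar, Krishnaswamy and Sinop [ACKS15] proved APX-hardness of Euclidean $k$-means by a reduction from Vertex Cover. The paper [BGJ20] analyzes the same reduction for $k$-median.

The largest published factors that we know for the continuous problems are due to Cohen-Addad, Karthik and Lee [CKL22]. They are $1.015$ for $k$-median and $1.06$ for $k$-means, under randomized reductions. Assuming a dense form of the Johnson Coverage Hypothesis, they become $1.08$ and $1+1/e$. These results concern polynomial time. Reductions from Unique Games are not a route to Theorem 1, since that problem has a subexponential algorithm [ABS10].

On running time, the closest work is by Karthik and Minzer [KM26], following [CKSS26]. They rule out $(1+\varepsilon)$-approximation schemes with running time $2^{(k/\varepsilon)^{1-\delta}}\mathrm{poly}(n,d)$ over a wide range of parameters. Their hypothesis is weaker than ours, and their bound captures the dependence on $\varepsilon$ as $\varepsilon\to0$. Our concern is the opposite regime, in which the factor is as large as possible.

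### 1.2 Comparison with [BGJ20] and [CKL22], and Technical Contribution

In [BGJ20], an edge is mapped to its indicator vector. For the hypergraphs on which coverage is hard within $1-1/e$, this map loses most of the gap, because one vertex is a small part of a hyperedge. The geometry proposed in [CKL22] avoids the loss: a point is a $Z$-set and its intended centers are its $(Z-1)$-subsets. The difficulty is to obtain hard instances of this shape. We do so in two steps.

**A random lift (Section 3).** We place a hypergraph with $M$ vertex colors into this geometry, at a cost of $\mathrm{poly}(M)$ in size. Soundness rests on a dense model lemma, proved by the duality method of [Gow10, RTTV08] as used for random sets in [CG16]. Giving every vertex its own color would make the size a large polynomial. To reuse colors, we need hard hypergraphs that already lie in Euclidean space, with very short hyperedges and only $n^{o(1)}$ vertices in any ball of constant radius.

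**A geometrically local PCP (Section 4).** We construct such hypergraphs by routing a formula along random walks in a Hamming graph. Routing is an established tool for short PCPs [DM11, BMV24]. Here every step must be short, and a contradiction must survive the deletion of all but a small constant fraction of the steps. We then apply the composition of Dinur and Harsha [DH13] and the gadget of Feige [Fei98], both of which preserve locality.

## 2 Useful Facts and Inequalities

Logarithms are binary. Constants in $O(\cdot)$ may depend on the fixed parameters, except in terms $O(\varepsilon)$. "With high probability" means with probability $1-o(1)$.

**Fact 1 ([Din07]).** *There are constants $\gamma_0,\Delta>0$ and a polynomial-time map from 3CNF formulas with $N_0$ clauses to 3CNF formulas $\Psi$ with $N$ clauses, $N_0\le N\le N_0\,\mathrm{polylog}\,N_0$, in which each variable occurs at most $\Delta$ times. If the input is satisfiable (a Yes instance), so is $\Psi$. Otherwise (a No instance), every assignment violates at least $\gamma_0N$ clauses.*

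Throughout, $\Psi$ is this formula and $\Lambda=\lambda(N)$.

**Fact 2 (Assignment testers [DR06, BGHSV06]).** *For every $\rho>0$ there are $c>0$ and a polynomial-time map from Boolean circuits to 3CNF formulas, on the circuit's inputs and auxiliary variables, with two properties. Every accepted input extends to a satisfying assignment. If an assignment violates less than a $c$ fraction of the clauses, its input part is within relative Hamming distance $\rho$ of an accepted input.*

**Fact 3 ([Rao11]).** *Fix $\xi>0$ and a bound on the number of answers. For all sufficiently large $t$ and every two-player game of value at most $v$, the probability of winning at least $(v+\xi)t$ of $t$ parallel copies is at most $\xi$.*

**Fact 4 (Reed–Solomon concatenated with Hadamard).** *For every $\kappa>0$ there is a field $\Sigma$ of characteristic two with polynomial-time computable $\mathbb F_2$-linear codes $\mathrm{Enc}:\{0,1\}^b\to\Sigma^J$, $J=\mathrm{poly}(b)$, such that encodings of distinct strings agree in at most $\kappa J$ places.*

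**Fact 5 ([MMR19]).** *With high probability, a Gaussian map into $O(\varepsilon^{-2}\log n)$ dimensions preserves within $1\pm\varepsilon$ the cost of every partition of $n$ points, where each part is served by its best center.*

**Fact 6 (see [KSS10]).** *For fixed $\xi>0$ one can compute in polynomial time a set of candidate centers that contains a solution of cost at most $(1+\xi)OPT_p(\mathcal X,k)$.*

The following inequality limits what an arbitrary center can do.

**Lemma 4.** *If a finite set $\mathcal F$ has pairwise distances at least $\sqrt2$, then every point $c$ satisfies $\sum_{F\in\mathcal F}(1-\|F-c\|^2)_+\le1$.*

*Proof.* Let $F_1,\dots,F_r$ give the positive terms, with $r\ge1$. Then
$$\sum_i\|F_i-c\|^2\ge\frac1r\sum_{i<j}\|F_i-F_j\|^2\ge r-1.\qquad\square$$

## 3 Inapproximability of Euclidean $k$-Median

All our lower bounds come from one reduction.

**Theorem 5.** *Fix $\varepsilon>0$, $\beta\ge1$ and $p\in\{1,2\}$. A randomized polynomial-time reduction maps $\Psi$ to an instance $(\mathcal X,k)$ such that, with high probability, $k\le n=|\mathcal X|\le N\Lambda^{O(1)}$ and:*

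1. *in the Yes case, $OPT_p(\mathcal X,k)\le(1+\varepsilon)n$;*
2. *in the No case, $OPT_p(\mathcal X,\beta k)\ge(1+c_pe^{-\beta}-\varepsilon)n$.*

*Proof of Theorems 1 and 2 and Corollary 1.1.* Reduce the dimension by Fact 5. For small enough $\varepsilon$, the cost of an $(\alpha,\beta)$-approximation distinguishes the two cases. We have $n\le N_0\lambda(N_0)^{C_0}$ for some constant $C_0$. With $C=C_0+1$, this gives $n/\lambda(n)^C=o(N_0)$, contradicting rETH. Theorem 1 is the case $p=\beta=1$.

The first claim of the corollary follows from $k\le n$. For the second, repeat every point $2^{\lceil n^{1/(1+\delta)}\rceil}$ times. $\square$

The reduction starts from the following hypergraphs, which are constructed in Section 4.

**Theorem 6.** *For every $\varepsilon>0$ there is a constant $Z\ge2$ and a randomized polynomial-time reduction from $\Psi$ with the following output: a $Z$-partite $Z$-uniform hypergraph $(V,\mathcal E)$ without repeated hyperedges, an integer $k_0$, a coloring $\chi:V\to[M]$, and a map $\psi$ from $V\cup\mathcal E$ to a Euclidean space. With high probability:*

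- **(a)** *$k_0\le|\mathcal E|\le N\Lambda^{O(1)}$, $\ \Lambda\le M\le\Lambda^{O(1)}$, and $|V|\le Mk_0$.*
- **(b)** *$\|\psi(v)-\psi(S)\|\le\varepsilon$ whenever $v\in S\in\mathcal E$, and $\|\psi(v)-\psi(v')\|\ge4$ for distinct vertices of the same color.*
- **(c)** *In the Yes case, some $k_0$ vertices meet every hyperedge.*
- **(d)** *In the No case, every $w:V\to[0,1]$ satisfies*
$$\mathbb E_{S\in\mathcal E}\prod_{v\in S}(1-w(v))\ge\exp\Big(-\frac1{k_0}\sum_vw(v)\Big)-\varepsilon .$$

We take $\varepsilon\le1/10$ and prove Theorem 5 with errors $O(\varepsilon)$, which suffices.

**Construction of the instance.** Let $V_1,\dots,V_Z$ be the parts, and put
$$\tau=\frac{\varepsilon}{ZM^Z},\qquad Q=Z\lceil4M/\tau\rceil^4,\qquad k=\Big\lfloor(1+\varepsilon)\frac{k_0Q^{Z-1}}M\Big\rfloor .$$
For $x\in[Q]^Z$, the *$i$-line* $L_i(x)$ is obtained by erasing coordinate $i$. Represent $x$ and $L=L_i(x)$ in $\mathbb R^{Z\times Q}$ by
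$$\mathbf 1_x=\sum_j\mathbf e_{j,x_j},\qquad \mathbf 1_L=\mathbf 1_x-\mathbf e_{i,x_i}.$$
Give every line an independent uniform color $\varphi(L)\in[M]$.

- For $v\in V_i$ and each $i$-line $L$ with $\varphi(L)=\chi(v)$, define the *site* $F(v,L)=(\psi(v),\mathbf 1_L)$.
- For $S=(v_1,\dots,v_Z)\in\mathcal E$ and each $x$ with $\varphi(L_i(x))=\chi(v_i)$ for all $i$, put the point $P(S,x)=(\psi(S),\mathbf 1_x)$ in $\mathcal X$. Its *own sites* are the $Z$ sites $F(v_i,L_i(x))$.

Sites are used only in the analysis. Clearly $n\le|\mathcal E|Q^Z\le N\Lambda^{O(1)}$.

The next lemma replaces a function on one sparse color class by a bounded function on all lines.

**Lemma 7.** *With high probability, the following holds for every $i\in[Z]$ and $a\in[M]$. Let $\nu=M\cdot\mathbb 1[\varphi=a]$ on the $i$-lines. For every $[0,1]$-valued function $f$ on the $i$-lines there is a $[0,1]$-valued $\tilde f$ such that*
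$$\Big|\mathbb E_x\Big[(\nu f-\tilde f)(L_i(x))\prod_{j\ne i}h_j(L_j(x))\Big]\Big|\le\tau \tag{1}$$
*for all $[0,1]$-valued $h_j$. If $f\equiv1$, one can take $\tilde f\equiv1$.*

*Proof.* Identify the $i$-lines with $[Q]^{Z-1}$. Let $\mathcal T$ consist of the functions $\pm\prod_{j\ne i}h_j$ on this set, where $h_j$ is $\{0,1\}$-valued and does not depend on coordinate $j$. Then $|\mathcal T|\le2^{ZQ^{Z-2}}$. Once $x_i$ is fixed, the product in (1) lies in the convex hull of $\mathcal T$. So it suffices to ensure $\mathbb E[(\nu f-\tilde f)G]\le\tau$ for all $G\in\mathcal T$.

Let $s=\lceil2M/\tau\rceil^2$, and let $G'$ be an average of $s$ members of $\mathcal T$. By Hoeffding's inequality,
$$|\mathbb E[(\nu-1)G'_+]|\le\tau/2 \tag{2}$$
fails with probability at most $2\exp(-\tau^2Q^{Z-1}/(2M^2))$. The choice of $Q$ allows a union bound over all $ZM|\mathcal T|^s$ choices of $i,a,G'$. Assume (2) holds for all of them. This already settles the case $f\equiv1$.

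Suppose that some $f$ has no suitable $\tilde f$. By the minimax theorem, one $G$ in the convex hull of $\mathcal T$ satisfies $\mathbb E[(\nu f-\tilde f)G]>\tau$ for every $\tilde f$. Taking $\tilde f=\mathbb 1[G>0]$ gives $\mathbb E[(\nu-1)G_+]>\tau$.

Sample $s$ members from the convex combination defining $G$. By a variance bound, some resulting average $G'$ has $\mathbb E|G-G'|\le s^{-1/2}\le\tau/(2M)$. Since $|\nu-1|\le M$, this contradicts (2). $\square$

For $v\in V_i$, let $\nu_v$ be the function $\nu$ for direction $i$ and color $\chi(v)$. Given $[0,1]$-valued functions $f_v$, replace one factor at a time using (1). For each hyperedge $(v_1,\dots,v_Z)$ this gives
$$\Big|\mathbb E_x\prod_i(\nu_{v_i}f_{v_i})(L_i(x))-\mathbb E_x\prod_i\tilde f_{v_i}(L_i(x))\Big|\le ZM^{Z-1}\tau\le\varepsilon. \tag{3}$$
With $f_v\equiv1$ we obtain $n=(1\pm\varepsilon)n_0$, where $n_0=|\mathcal E|Q^Z/M^Z$. In particular,
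$$k/n=O(M^{Z-1}/Q)=o(1).$$

### 3.1 Completeness

By (1), each vertex has at most $(1+\tau)Q^{Z-1}/M$ sites. Open all sites of the $k_0$ vertices in (c). This uses at most $k$ centers. Every point has one of its own sites open, at squared distance at most $1+\varepsilon^2$.

### 3.2 Soundness

Let $C$ be any set of at most $\beta k$ centers. Give each site the weight
$$w(F)=\max_{c\in C}\,(1-\|F-c\|^2)_+ .$$
Sites on distinct lines are at distance at least $\sqrt2$. Sites on the same line come from vertices of the same color, so they are at distance at least $4$. Lemma 4 therefore gives $\sum_Fw(F)\le\beta k$.

For $P\in\mathcal X$, let $u(P)$ be the product of $1-w(F)$ over its own sites.

**Lemma 8.** *All but $o(n)$ points $P$ have cost at least $1+c_pu(P)-9\varepsilon$.*

*Proof.* Let $c$ be the center nearest to $P=P(S,x)$. The claim is immediate if $\|P-c\|\ge\sqrt2$, so assume otherwise. Write $c_{i,j}$ for the coordinates of $c$ in $\mathbb R^{Z\times Q}$. Call $P$ *exceptional* if $c_{i,x_i}>\varepsilon$ for every $i$.

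We have $\sum c_{i,j}^2\le(\sqrt Z+\sqrt2)^2\le4Z$. So at most $(4Z/\varepsilon^2)^Z$ values of $x$ occur among the exceptional points of one center. Suppose two of these points have the same $x$. In each part, their vertices have the same color, and their $\psi$-images are within $2\sqrt2+2\varepsilon<4$. By (b) the vertices coincide, and hence so do the hyperedges. Thus there are $O(k)=o(n)$ exceptional points.

If $P$ is not exceptional, choose $i$ with $c_{i,x_i}\le\varepsilon$. Let $F=F(v_i,L_i(x))$ and $P'=F+\mathbf e_{i,x_i}$. Then $\|P-P'\|\le\varepsilon$ and
$$\|P'-c\|^2=\|F-c\|^2+1-2c_{i,x_i}\ge2-w(F)-2\varepsilon .$$
It follows that $\|P-c\|\ge\sqrt{2-w(F)}-3\varepsilon$, and so $\|P-c\|^p\ge(2-w(F))^{p/2}-9\varepsilon$. By concavity,
$$(2-w(F))^{p/2}\ge1+c_p(1-w(F))\ge1+c_pu(P).\qquad\square$$

It remains to bound the sum of the $u(P)$. Let $f_v(L)=1-w(F(v,L))$ where this site exists, and $f_v(L)=1$ elsewhere. Each $x\in[Q]^Z$ defines a weighting of the hypergraph by
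$$w_x(v)=1-\tilde f_v(L_i(x))\qquad(v\in V_i).$$
Applying (1) with $h_j\equiv1$, both to $f_v$ and to the constant function, gives
$$\mathbb E_x\sum_vw_x(v)\le\frac M{Q^{Z-1}}\sum_Fw(F)+2\tau|V|\le\big((1+\varepsilon)\beta+2\varepsilon\big)k_0 .$$
Now (3), property (d) and Jensen's inequality yield
$$\frac1{n_0}\sum_Pu(P)\ge\mathbb E_x\mathbb E_S\prod_{v\in S}(1-w_x(v))-\varepsilon\ge e^{-(1+\varepsilon)\beta-2\varepsilon}-2\varepsilon .$$
With Lemma 8, this gives $\Phi_p(C,\mathcal X)\ge(1+c_pe^{-\beta}-O(\varepsilon))n$ and proves Theorem 5.

## 4 Vertex Coverage of Geometrically Local Hypergraphs

We prove Theorem 6 in three stages. The first produces local constraints on long labels. The second makes the labels short. The third turns the constraints into hyperedges.

### 4.1 Routing a Formula through a Hamming Graph

Fix a constant $\delta\in(0,1/2)$ and set
$$g=\Big\lceil\sqrt{\tfrac{\log N}{\log\log N}}\Big\rceil,\quad m=g^2,\quad \ell=g\lceil\ln(4/\delta)\rceil,\quad T=2g\lceil\log g\rceil,\quad \eta=\delta^T/8 .$$
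Let $q$ be the least integer with $q^{m-g}\ge N/\eta$, and let $Y=[q]^m$. Then $q=(1+o(1))\log N\ge m$. Both $q^g$ and $1/\eta$ are $\Lambda^{O(1)}$, and minimality of $q$ gives $q^{m-g}=O(N/\eta)$. Hence
$$N\le|Y|\le N\Lambda^{O(1)} .$$

A *step* in $Y$ consists of $\ell$ independent moves. Each move chooses a uniform coordinate and gives it a uniform value. There are $D=(mq)^\ell=\Lambda^{O(1)}$ equally likely steps. For $u\in Y$ and $s\in[D]$, we call $(u,s)$ a *slot*, and say that it *points to* the resulting vertex $\Gamma(u,s)$. The transition matrix is symmetric, so exactly $D$ slots point to each vertex.

A *hop* is two consecutive steps. We identify it with its pair of ends. A *random hop* starts at a uniform vertex.

**Lemma 9.** *In randomized polynomial time one can define labels of a common length for the vertices of $Y$, a validity test for each vertex, and a symmetric consistency test for each pair. With high probability, the label length and the circuit sizes of the tests are $\Lambda^{O(1)}$, and:*

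1. *in the Yes case, some labeling is valid everywhere and consistent on all pairs;*
2. *in the No case, for every labeling, the ends of a random hop are both valid and mutually consistent with probability less than $2\delta$.*

*Proof.* **Placing the clauses.** Give each vertex $h=\lceil(2/\gamma_0)\ln|Y|\rceil$ independent random clauses of $\Psi$. A vertex avoids a fixed set of at least $\gamma_0N/2$ clauses with probability at most $1/|Y|$. So the probability that some $N$ vertices all avoid it is at most $1/N!$. By a union bound over $2^N$ sets, with high probability
$$\text{any $N$ vertices together miss fewer than $\gamma_0N/2$ clauses.} \tag{4}$$

Call two distinct vertices *linked* if their clauses share a variable. The expected number of linked pairs is at most $3\Delta h^2|Y|^2/N$. By Markov's inequality, their number is at most $N\Lambda^{O(1)}$ with high probability. Fix a placement with these two properties.

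**Routes.** A *walk* consists of $T$ hops. It is *long* if its moves choose at least $m-g$ distinct coordinates. A walk fails to be long with probability at most
$$m^g(1-1/g)^{2\ell T}\le2^T(\delta/4)^T\le\delta^T/2 .$$
From any start, the probability that a walk is long and ends at a given vertex is at most $q^{-(m-g)}\le\eta/N$.

A *trial* takes two independent walks from a common uniform start. It is a *route* if both walks are long and their final vertices are linked. We regard a route as a path of $2T$ hops between these two vertices. The end of the first walk is uniform, so a trial is a route with probability at most
$$N\Lambda^{O(1)}\cdot\frac1{|Y|}\cdot\frac\eta N\le\frac{\Lambda^{O(1)}}N. \tag{5}$$

A *strategy* consists of two things. The first is a symmetric set $G$ of hops that contains a random hop with probability at least $\delta$. The second is an assignment, at every vertex, to the variables of its clauses. This assignment must satisfy those clauses if the vertex is an end of a hop in $G$. A route *refutes* the strategy if all its hops lie in $G$ and its ends disagree on a shared variable.

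We claim that, in the No case, a trial refutes a fixed strategy with probability at least $1/(N\Lambda^{O(1)})$.

Let $A$ be the transition matrix of a hop, with the entries outside $G$ set to zero. Since $A$ is symmetric and $T$ is even, the spectral theorem and Jensen's inequality give
$$\langle\mathbf 1,A^T\mathbf 1\rangle\ge\langle\mathbf 1,A\mathbf 1\rangle^T\ge\delta^T .$$
Here $A^T$ is the $T$-th power and the inner product uses the uniform measure. So a walk from a uniform start is long and stays in $G$ with probability at least $\delta^T/2=4\eta$. For at least a $2\eta$ fraction of starts, this probability is at least $2\eta$.

Fix such a start. Let $\pi(y)$ be the probability that the walk is long, stays in $G$ and ends at $y$. The values $\pi(y)<\eta/|Y|$ sum to at most $\eta$, and every value is at most $\eta/N$. Thus at least $N$ vertices have $\pi(y)\ge\eta/|Y|$.

Let $B$ be the set of variables on which two of these vertices disagree. Give every other variable they hold its common value, and extend arbitrarily. By (4), this assignment violates at most $\gamma_0N/2+\Delta|B|$ clauses. Hence $|B|\ge\gamma_0N/(2\Delta)$. A pair of vertices shares at most $3h$ variables, so at least $\gamma_0N/(6\Delta h)$ pairs disagree. The probability of refutation is therefore at least
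$$2\eta\cdot\frac{\gamma_0N}{6\Delta h}\cdot\Big(\frac\eta{|Y|}\Big)^2\ge\frac1{N\Lambda^{O(1)}},$$
as claimed.

**Sampling the routes.** There are at most $2^{|Y|(D^2+3h)}\le2^{N\Lambda^{O(1)}}$ strategies. We run $N^2\Lambda^{O(1)}$ independent trials, enough to refute all of them with high probability in the No case. In either case, by (5), the trials yield at most $N\Lambda^{O(1)}$ routes with high probability.

Call a vertex *heavy* if it lies on more than $2/\delta$ times the average number of routes. At most a $\delta/2$ fraction of vertices are heavy. Discard the routes through heavy vertices. Every vertex now lies on $\Lambda^{O(1)}$ routes.

**The labels.** A label of $y$ contains an assignment to the variables of its clauses. It also contains one *message* for each remaining route through $y$. A message is an assignment to the variables shared by the ends of the route.

The label is *valid* if its assignment satisfies the clauses of $y$ and agrees with the messages of the routes ending at $y$. Two labels are *consistent* if they have the same message for every common route.

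Part 1 follows by using a satisfying assignment everywhere. Suppose a labeling violates part 2. Its valid and consistent hops with no heavy end have probability at least $\delta$, so they define a strategy. A route refuting it has no heavy vertex and was therefore kept. Its message is the same at every vertex along it. So its two ends agree on their shared variables, a contradiction. $\square$

### 4.2 Reducing the Alphabet

A *Label Cover* instance is a distribution on edges between left and right questions. Each edge carries a projection from the labels of its left end to the labels of its right end. The value is the largest probability, over labelings, that the left label projects to the right one. An edge whose left question has no labels counts as unsatisfied.

**Lemma 10.** *For every $\sigma>0$ there are $\delta>0$ and a randomized polynomial-time reduction to Label Cover, with label sets of constant size, such that with high probability:*

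1. *Every question has a location in $Y$, and each location has between $1$ and $\Lambda^{O(1)}$ questions of each side.*
2. *The ends of every edge have locations at Hamming distance at most $\ell$. The left end of a random edge is uniform, and so is the location of its right end.*
3. *The value is $1$ in the Yes case and less than $\sigma$ in the No case.*

Assume $\sigma<1$ and put
$$r=\lceil2/\sigma^2\rceil,\quad\theta=\sigma^2/16,\quad\gamma=\sigma^2/320,\quad\kappa=\sigma^2\theta^2\gamma^2/8,\quad\delta=\kappa^2/2 .$$
Apply Lemma 9 with this $\delta$, and encode its labels using Fact 4 with this $\kappa$.

**The inner game of a vertex $u$.** A *position* is a pair $(s,j)\in[D]\times[J]$. A word $W\in\Sigma^{[D]\times[J]}$ is *legal* if each row $W(s,\cdot)$ encodes a valid label of $\Gamma(u,s)$ and these labels are pairwise consistent.

Legality has a circuit of size $\Lambda^{O(1)}$. Apply Fact 2 to it with $\rho=\gamma/\log|\Sigma|$. Repeat clauses so that all $u$ have equally many, losing at most a factor $2$ in the rejection probability. The *cells* are the positions of the word and the auxiliary bits.

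In the *basic game*, Alice receives a uniform clause and an independent uniform position $\pi$. These specify a list of four cells: the three containing the bits of the clause, followed by $\pi$. She assigns values to these cells that satisfy the clause. Bob receives a uniform cell from the list and assigns it a value. They *agree* if they give this cell the same value.

Bob's strategy is an assignment to all cells. So there is a constant $c'\in(0,1/2]$ with the following property: if the players disagree with probability less than $c'$, then Bob's word differs from a legal word in at most $\gamma DJ$ positions.

The *inner game* consists of $t$ parallel copies, for a large constant $t$, with one change. A uniform index $i^*\in[t]$ is revealed only to Alice, and in that copy Bob receives the fourth cell. We call this cell the *special position*. The *output* is the pair formed by the special position and Bob's value for it in copy $i^*$. Hiding the decoded position among many others is in the spirit of [DM11].

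**Lemma 11.** *Let $\mathcal B$ be a set of (position, symbol) pairs, of which every legal word contains fewer than $\gamma DJ$. For any strategies, the probability that the players agree in all copies and the output lies in $\mathcal B$ is at most $20\gamma$.*

*Proof.* Call a copy of the basic game a *hit* if Bob's cell is $\pi$ and, together with his answer, it forms a pair in $\mathcal B$.

Consider an auxiliary game in which Alice also receives an independent coin, equal to $1$ with probability $c'$. The players win if they agree and, when the coin is $1$, there is a hit. For any deterministic strategies, either they disagree with probability at least $c'$, or a hit has probability at most $2\gamma$. Hits do not depend on the coin. So the value is at most $1-c'(1-2\gamma)$.

Take any strategies for $t$ unmodified copies of the basic game, and use them in the auxiliary game, ignoring the coins. Condition on an outcome with agreement everywhere and more than $4\gamma t$ hits. The number of lost copies is then binomial with mean at most $c'(1-4\gamma)t$. For large $t$, it is at most $c'(1-3\gamma)t$ with probability at least $1/2$. Fact 3 with $\xi=c'\gamma$ gives
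$$\Pr[\text{agreement everywhere and more than }4\gamma t\text{ hits}]\le2c'\gamma\le\gamma .$$
This remains true if Alice is told an independent uniform $i^*$. The set of hits is independent of $i^*$, so
$$\Pr[\text{agreement everywhere and copy }i^*\text{ is a hit}]\le5\gamma .$$
The inner game arises by conditioning on Bob receiving the fourth entry in copy $i^*$, an event of probability $1/4$. $\square$

*Proof of Lemma 10.* We compose as in [DH13]. A left question, located at $y$, consists of a uniform pair $(y,j)\in Y\times[J]$ and $r$ independent *components*. Each component is a uniform slot $(u,s)$ pointing to $y$, together with a question for Alice in the inner game of $u$, conditioned on the special position being $(s,j)$. A label consists of $r$ answers for Alice that give the same value to their special positions.

To complete an edge, choose a uniform component and sample Bob's question. The right question is $u$ together with Bob's question, and it is located at $u$. The projection reads off Alice's values for Bob's cells.

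Properties 1 and 2 hold by construction. In the Yes case, encode the labeling from Lemma 9 and extend each legal word by Fact 2. This satisfies all edges.

Now suppose a labeling has value at least $\sigma$. Sample Bob's question independently for every component, and let $X_i$ indicate agreement in component $i$. Since $\mathbb E(\sum_iX_i)^2\ge\sigma^2r^2$, some two components, say the first two, satisfy
$$\Pr[X_1=X_2=1]\ge\sigma^2-1/r\ge\sigma^2/2 .$$
On this event their output symbols $O_1,O_2$ are equal.

Call $(\pi,o)$ *popular* for $u$ if, given special position $\pi$, the output symbol in the inner game of $u$ equals $o$ with probability at least $\theta$. This depends only on the right labeling, and there are at most $DJ/\theta$ popular pairs. Given $(y,j)$, the two components and their outputs are independent. So the probability that $O_1=O_2$ and one of the outputs is unpopular is at most $2\theta$.

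For each $u$, build a list of legal words greedily. Add a word as long as there is one containing at least $\gamma DJ$ popular pairs not contained in earlier words. The list has at most $1/(\theta\gamma)$ members. The remaining popular pairs form a set $\mathcal B$ as in Lemma 11. Given $u$, a single component is distributed as the inner game, with the other components acting as Alice's private randomness. So with probability at least
$$\sigma^2/2-2\theta-40\gamma=\sigma^2/4,$$
we have $O_1=O_2$ and each output is contained in a word of the corresponding list.

From each nonempty list draw independent uniform words $W_u,W'_u$. If $(u_1,s_1)$ and $(u_2,s_2)$ are the two slots, then
$$\Pr\big[W_{u_1}(s_1,j)=W'_{u_2}(s_2,j)\big]\ge\frac{\sigma^2}4(\theta\gamma)^2=2\kappa,$$
where an empty list counts as failure. The index $j$ is independent of the slots and words. By Fact 4, the two rows are therefore equal with probability at least $\kappa$.

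For each $y$, choose a uniform slot $(u,s)$ pointing to it, and let $a_y$ be the label encoded by $W'_u(s,\cdot)$. Choose $a_y$ arbitrarily if that list is empty. We can fix all these choices so that
$$\Pr_{u,s}\big[W_u(s,\cdot)=\mathrm{Enc}(a_{\Gamma(u,s)})\big]\ge\kappa .$$
By Cauchy–Schwarz, two independent slots of a uniform $u$ both have this property with probability at least $\kappa^2=2\delta$. The vertices they point to are distributed as the ends of a random hop. Their labels are valid and consistent because $W_u$ is legal. In the No case this contradicts Lemma 9. $\square$

### 4.3 From Label Cover to Vertex Coverage

*Proof of Theorem 6.* Let $\varepsilon'=\varepsilon/5$. Choose $z\ge2$ such that $(1-1/z)^{zx}\ge e^{-x}-\varepsilon'$ for all $x\ge0$. Then choose $L$ with $(1-1/z)^L\le\varepsilon'$. Apply Lemma 10 with $\sigma=\varepsilon'/(zL)^2$.

**The gadget.** Following [Fei98], create a vertex $(i,a,\omega)$ for each $i\in[z]$, left question $a$ and label $\omega$ of $a$. It has the location of $a$. Let $k_0$ be $z$ times the number of left questions.

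A random set $S$ is drawn as follows. Pick a right question $b$ from its marginal, and $z$ independent edges at $b$, with left ends $a_i$ and projections $\mathrm{pr}_i$. Pick a uniform function $f$ from the labels of $b$ to $[z]$. Put
$$S=\{(i,a_i,\omega):f(\mathrm{pr}_i(\omega))=i\},$$
and give $S$ the location of $b$. In the Yes case, the $k_0$ vertices given by a satisfying labeling meet every such set.

In the No case, fix a vertex set $W$. Let $W_i=\{\omega:(i,a_i,\omega)\in W\}$ and $s=\sum_i|W_i|$. Then $\mathbb E s=z|W|/k_0$. For $i\ne i'$,
$$\Pr\big[s\le L\text{ and }\mathrm{pr}_i(W_i)\cap\mathrm{pr}_{i'}(W_{i'})\ne\emptyset\big]\le L^2\sigma .$$
To see this, label each $a$ by a random $\omega$ with $(i,a,\omega)\in W$. Label each $b$ by taking a random edge at $b$ and projecting a random member of the corresponding $W_{i'}$. The expected value of this labeling is at least $L^{-2}$ times the displayed probability.

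When the projected lists are disjoint, $S$ avoids $W$ with probability at least $(1-1/z)^s$ over $f$. By Jensen's inequality,
$$\Pr[S\cap W=\emptyset]\ge\mathbb E(1-1/z)^s-2\varepsilon'\ge e^{-|W|/k_0}-3\varepsilon'. \tag{6}$$

**Sampling and padding.** Sample $\lceil\Lambda\rceil k_0$ sets independently. There are $2^{O(k_0)}$ choices of $W$. By Hoeffding's inequality, with high probability (6) holds on the sample for all $W$, with error $4\varepsilon'$. By the Chernoff bound, each location receives $\Lambda^{O(1)}$ sets.

Number the labels of each left question within $[A]$, where $A$ is a constant. Divide the vertices into $zA$ parts according to $i$ and the number of the label. Add one empty part, so that $Z=zA+1$. Each sampled set has at most one vertex in each part. In every part that it misses, give it a new private vertex, at the location of the set. The resulting hyperedges are distinct, and (c) still holds.

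If $|W|\le k_0\ln(1/\varepsilon)$, the private vertices of $W$ meet an $o(1)$ fraction of the hyperedges. So at least an $e^{-|W|/k_0}-\varepsilon$ fraction avoid $W$. For larger $W$ this bound is trivial. To obtain (d), put each $v$ in $W$ independently with probability $w(v)$ and apply Jensen's inequality.

**Geometry.** Let $R=\lceil\sqrt{2\ell}/\varepsilon\rceil$. Define $\psi$ by sending an object located at $y$ to $R^{-1}\sum_{i=1}^m\mathbf e_{i,y_i}$. Hamming distance at most $\ell$ becomes Euclidean distance at most $\varepsilon$. Hamming distance at least $8R^2$ becomes Euclidean distance at least $4$.

Since $8R^2=O(g)$, a Hamming ball of this radius contains $(mq)^{O(g)}=\Lambda^{O(1)}$ locations, and hence $\Lambda^{O(1)}$ vertices. Greedy coloring gives (b) with $M=\Lambda^{O(1)}$ colors. Enlarging $M$ if necessary gives (a). $\square$

## 5 Tightness of the Bi-criteria Hardness

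We now prove Theorem 3. Rounding a linear program with $\beta k$ centers leaves a point without any of its fractional centers with probability at most $e^{-\beta}$. We show that a few additional centers keep almost all such points within about $\sqrt2$ times their fractional distance. The only alternative is that a solution cheaper than the fractional one can be found.

Take $\varepsilon\le1/10$. It suffices to obtain expected cost at most $(1+(c_p+O(\varepsilon))e^{-\beta})OPT_p(\mathcal X,k)$. Markov's inequality and repetition then give such a bound with high probability. Put
$$\zeta=\varepsilon^2/16,\qquad\theta=\varepsilon^2\zeta^2/32,\qquad\eta=\varepsilon\theta,\qquad K=2/(\eta\theta).$$
These symbols are unrelated to those of Section 4.

### 5.1 Rounding the Linear Program

Take the candidates of Fact 6 with $\xi=\varepsilon e^{-\beta}$. If $k<1/\varepsilon$, find the best $k$ candidates by enumeration. Otherwise solve the standard LP relaxation.

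Its solution is a measure $y$ of total mass $k$ on the candidates. We split candidates into co-located copies whenever convenient. Each point $x$ is then assigned to a set $F_x$ of mass $1$. Write
$$\mu(x)=a_x^p=\int_{F_x}\|x-f\|^p\,dy(f),\qquad A=\mu(\mathcal X)\le(1+\xi)OPT_p(\mathcal X,k).$$

The rounding follows [MMSW16]. For $b\ge2$, let $\rho(v)$ be the least radius of a closed ball about $v$ with mass at least $1/b$. Go through these balls, for all points and candidates, in order of increasing radius. Keep a ball if it shares no candidate with the balls already kept.

Take a piece of mass $1/b$ from each kept ball, and divide the remaining mass into pieces of mass $1/b$, the last possibly smaller. Open one random candidate from each piece, in proportion to $y$. This opens at most $bk+1$ centers and has two properties:

- Every point or candidate $v$ has a center within $3\rho(v)$, because its ball meets a kept ball that is no larger.
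- A set of mass $m$ receives no center with probability at most $e^{-bm}$.

For $m\in[0,1]$, convexity gives $e^{-bm}\le(1-e^{-b})(1-m)+e^{-b}$. Suppose $x$ is certain to have a center within distance $B_x$. Integrate this inequality over $t\in[0,B_x^p]$, with $m$ the mass of $\{f\in F_x:\|x-f\|^p\le t\}$. The result is
$$\mathbb E[\text{cost of }x]\le\mu(x)+e^{-b}\big(B_x^p-a_x^p\big). \tag{7}$$
By Markov's inequality $\rho(x)\le2a_x$, so $B_x=6a_x$ is always available.

Let $F'_x=\{f\in F_x:\|x-f\|\le(1+\zeta)a_x\}$. Again by Markov's inequality, $y(F'_x)\ge\zeta/2$. Call $x$ *spread* if every ball of radius $\varepsilon a_x$ about a member of $F'_x$ has mass less than $\eta/2$. If $x$ is not spread and $b\ge2/\eta$, we can take
$$B_x=(1+\zeta+3\varepsilon)a_x\le\sqrt2\,a_x .$$

### 5.2 Serving the Spread Points

Say that a center *reaches* $x$ if it is within $\sqrt2(1+\varepsilon)a_x$ of $x$. Say that it *improves* $x$ if it is within $(1-\zeta)a_x$.

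**Lemma 12.** *Let $U$ be a set of spread points with $\mu(U)>\varepsilon A$. Either some input point reaches a subset of $U$ of $\mu$-weight at least $A/(\varepsilon k)$, or the midpoint of some two candidates improves a subset of $U$ of $\mu$-weight at least $A/(Kk)$.*

*Proof.* For a candidate $f$, let $U_f=\{x\in U:f\in F'_x\}$. Draw $x,x'$ independently from $U_f$ in proportion to $\mu$. Let $u,u'$ be their unit directions from $f$, taken to be zero for a point at $f$.

Since $\mathbb E\langle u,u'\rangle=\|\mathbb Eu\|^2\ge0$, we have $\langle u,u'\rangle\ge-\varepsilon$ with probability at least $\varepsilon/2$. In that event,
$$\|x-x'\|^2\le2(1+\varepsilon)(1+\zeta)^2\max(a_x,a_{x'})^2\le2(1+\varepsilon)^2\max(a_x,a_{x'})^2 .$$
By symmetry, $x$ reaches $x'$ with probability at least $\varepsilon/4$.

Put $o(x,x')=y(F'_x\cap F'_{x'})$. Integrating over $f$ and using Cauchy–Schwarz gives
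$$\sum_{\substack{x,x'\in U\\x\text{ reaches }x'}}\mu(x)\mu(x')\,o(x,x')\ge\frac\varepsilon4\int\mu(U_f)^2\,dy(f)\ge\frac{\varepsilon\zeta^2\mu(U)^2}{16k}.$$
So for some $x$, the sum of $\mu(x')o(x,x')$ over the points $x'\in U$ that it reaches is at least $2\theta A/k$.

If the terms with $o(x,x')\le\eta$ contribute at least half, then $x$ reaches weight at least $\theta A/(\eta k)=A/(\varepsilon k)$.

Otherwise draw $f,f'$ independently from $F_x$, and consider $x'$ with $o=o(x,x')>\eta$. Since $x'$ is spread, with probability at least $o(o-\eta/2)\ge o\eta/2$ both candidates lie in $F'_{x'}$ and $\|f-f'\|>\varepsilon a_{x'}$. The parallelogram law then gives
$$\Big\|x'-\frac{f+f'}2\Big\|^2\le\big((1+\zeta)^2-\varepsilon^2/4\big)a_{x'}^2=(1-\zeta)^2a_{x'}^2 .$$
The expected weight improved by the midpoint is thus at least $\eta\theta A/(2k)=A/(Kk)$. $\square$

*Proof of Theorem 3.* Start with $U$ equal to the set of spread points. While $\mu(U)>\varepsilon A$, find a center as in Lemma 12 by exhaustive search. Remove the points it reaches, in the first case, or improves, in the second. This selects at most $\varepsilon k$ input points and at most $Kk$ midpoints. Let $I$ be the set of points removed by midpoints.

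*Case 1: $\mu(I)>\varepsilon A$.* Open the selected midpoints, and round with $b=\beta-K-1$. This uses at most $\beta k$ centers. By (7), the expected cost is at most $(1-\zeta\varepsilon+35e^{-b})A$, which is at most $A$ for large $\beta$.

*Case 2: $\mu(I)\le\varepsilon A$.* Open the selected input points, and round with $b=\beta-2\varepsilon$. Since $\varepsilon k\ge1$, this uses at most $\beta k$ centers. Outside a set of weight at most $2\varepsilon A$, every point has $B_x\le\sqrt2(1+\varepsilon)a_x$. By (7), the expected cost is at most
$$A+e^{-b}\Big(2^{p/2}(1+\varepsilon)^p-1+70\varepsilon\Big)A\le\big(1+(c_p+O(\varepsilon))e^{-\beta}\big)OPT_p(\mathcal X,k).\qquad\square$$

## 6 Conclusion

Under rETH, approximating Euclidean $k$-median within $1.152$ takes time $2^{n^{1-o(1)}}$. With $\beta k$ centers, the threshold between polynomial and nearly exponential time is $1+(\sqrt2-1+o(1))e^{-\beta}$ as $\beta\to\infty$.

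We do not determine the threshold for exactly $k$ centers. Theorem 3 needs large $\beta$, and we do not claim that $1+(\sqrt2-1)/e$ is optimal at $\beta=1$. It also remains open to derandomize the choice of routes in Lemma 9, and to obtain a $2^{\Omega(n)}$ bound at the same factor under Gap-ETH.
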